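# Every pair of Hausdorff and packing dimensions occurs for a transcendental Julia set

Claude

*Autonomous unpublished manuscript*

**Abstract.** For all $1\le s\le t\le 2$ we construct a transcendental entire function whose Julia set has Hausdorff dimension $s$ and packing dimension $t$. This determines the set of possible pairs. We also prescribe the growth of the covering numbers of the Julia set at all scales. In particular, its local lower box dimension can be any number in $[s,t]$.

## 1. Introduction

Let $f$ be a transcendental entire function with Julia set $J(f)$. Baker [1] proved that $J(f)$ contains a non-degenerate continuum. Hence its Hausdorff and packing dimensions satisfy
$$1\le \dim_H J(f)\le \dim_P J(f)\le 2 .$$
Which points of this triangle are attained? The best previous results are summarised in Burkart [7, Figure 1].

* The pair $(2,2)$ occurs, since $J(e^z)=\mathbb C$ (Misiurewicz [12]).
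* The pairs $(s,2)$ with $1<s<2$ occur. Stallard [17] realised these Hausdorff dimensions in the Eremenko–Lyubich class, and Rippon and Stallard [14] showed that the packing dimension in that class is always $2$.
* The pair $(1,1)$ occurs (Bishop [5]). Burkart and Lazebnik [8] gave further examples of Hausdorff dimension $1$.
* For every $s\in(1,2)$ and $\varepsilon>0$, some attained pair lies within $\varepsilon$ of $(s,s)$ (Burkart [7]). Thus the attained packing dimensions are dense in $(1,2)$.

To my knowledge it was not known whether every number in $(1,2)$ is a packing dimension, whether any interior point of the triangle is attained, or whether $\dim_HJ(f)=1<\dim_PJ(f)$ is possible. Nor do I know an earlier example whose local box dimension fails to exist. The following theorem settles these questions.

**Theorem 1.** *Let $1\le s\le t'\le t\le 2$. There is a transcendental entire function $f$ with*
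$$\dim_HJ(f)=s,\qquad \dim_PJ(f)=t,$$
*such that, for every bounded open set $V$ meeting $J(f)$, the set $J(f)\cap V$ has lower box dimension $t'$ and upper box dimension $t$.*

We prove a more precise statement. Let $N(E,r)$ be the least number of sets of diameter at most $r$ needed to cover $E$.

**Theorem 2.** *Let $1\le s<2$, and let $\psi:[0,\infty)\to[0,\infty)$ satisfy $\psi(0)=0$ and*
$$s(y-x)\le\psi(y)-\psi(x)\le 2(y-x)\qquad(0\le x\le y).\tag{1}$$
*There is a transcendental entire function $f$ of order zero such that $\dim_HJ(f)=s$ and, for every bounded open set $V$ meeting $J(f)$,*
$$\log_2N\big(J(f)\cap V,\,2^{-x}\big)=\psi(x)+o(x)\qquad(x\to\infty).$$

*Proof of Theorem 1 from Theorem 2.* If $s=2$, take $f(z)=e^z$. Otherwise let $\psi$ have slope $t$ on $[0,1]$, and slopes $t'$ and $t$ alternately on the intervals $[n!,(n+1)!]$. Then $\psi(x)/x$ has lower limit $t'$ and upper limit $t$. This gives the box dimensions.

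The packing dimension is the infimum of $\sup_n\overline{\dim}_BE_n$ over countable covers by bounded sets $E_n$. It is therefore at most $t$. By Baire's theorem, in any such cover some $\overline{E_n}$ contains a non-empty relatively open subset of $J(f)$. So it is also at least $t$. ∎

### Method and credit

The main idea comes from Banaji and Fraser's work [3] on infinitely generated self-conformal sets, which builds on Mauldin and Urbański [11]. They bound covering numbers by sorting the pieces of the set by size. Small pieces are counted by their positions alone, while large pieces are rescaled [3, Theorem 4.4].

They also exploit the fact that positions and sizes can be chosen independently. Very small pieces placed on a discretised Moran set pass the scaling of that set on to the limit set [3, Lemma 5.3 and Proposition 5.4]. Finitely many large pieces fix the Hausdorff dimension through the intermediate value theorem [3, Lemma 4.12]. For such limit sets, Banaji and Rutar [4] determined the covering numbers at all scales, and condition (1) is modelled on their result.

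We realise this mechanism with the inverse branches of a single entire function. The positions are its zeros. The large pieces are inverse branches of an iterated quadratic polynomial.

The function is an iterated polynomial times an infinite product, as in [5, 7]; such products go back to Baker [2]. The new feature is that each generation of zeros fills a discretised Cantor set of circles, rather than one circle. As in [8], the zeros lie just outside the ring that covers the next generation. This delays their effect on the expansion along the rings, which is what lets us control every scale.

## 2. Preliminaries

We write $\mathbb D(z,r)$ for an open disc. We use the following facts about planar sets without comment:

* $N(E,r/\lambda)\le C\lambda^2N(E,r)$ for $\lambda\geq1$;
* replacing $E$ by its $r$-neighbourhood changes $N(E,r)$ by a bounded factor;
* $N(\varphi(E),\lambda r)\le N(E,r)$ if $\varphi$ is $\lambda$-Lipschitz.

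Let $P_c(z)=z^2+c$ and $G_c(z)=\lim_n 2^{-n}\log^+|P_c^n(z)|$. We need four known facts.

**(Q1)** $G_c(z)$ is jointly continuous and $G_c\circ P_c=2G_c$. Also $G_c(z)=\log|z|+o(1)$ as $z\to\infty$, uniformly for bounded $c$. For $a>G_c(0)$, the set $\{G_c<a\}$ is a Jordan domain. See [9].

**(Q2)** $G_c(0)\to\infty$ as $c\to\infty$, and for each $g>0$ the set $\{c:G_c(0)=g\}$ is a Jordan curve (Douady and Hubbard [9]). This curve meets $(-\infty,-2)$, because $G_{-2}(0)=0$.

**(Q3)** If $G_c(0)>0$, then $P_c$ is hyperbolic. By Bowen's formula [6, 15], as $m\to\infty$,
$$\sum_{P_c^m(z)=0}|(P_c^m)'(z)|^{-\sigma}\longrightarrow\begin{cases}0,&\sigma>\dim_HJ(P_c),\\ \infty,&0<\sigma<\dim_HJ(P_c).\end{cases}$$
(The usual base point in $J(P_c)$ may be replaced by $0$, by Koebe's theorem on $\{G_c<2G_c(0)\}$.) For real $c<-2$, the set $J(P_c)$ is an expanding Cantor repeller in $\mathbb R$, and so has dimension less than $1$.

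**(Q4)** $\sup\{\dim_HJ(P_c):G_c(0)>0\}=2$. Indeed, Shishikura [16] showed that some parameters on the boundary of the Mandelbrot set have hyperbolic subsets of dimension arbitrarily close to $2$. Such subsets persist under perturbation, with continuously varying dimension.

Fix $s$ and $\psi$ as in Theorem 2. Choose $c_1$ with $g:=G_{c_1}(0)>0$ and $\dim_HJ(P_{c_1})>s$. Put
$$\Gamma=\{c:G_c(0)=g\},\qquad \Lambda=\{c:|G_c(0)-g|<g/100\},$$
and choose $c_0\in\Gamma\cap(-\infty,-2)$. From now on $c\in\Lambda$.

Define sets $K_k\subset U_k\subset U_k^+$ by
$$K_0=\{G_c\le1.6g\},\qquad U_0=\{G_c<1.7g\},\qquad U_0^+=\{G_c<1.8g\},$$
and, for $k\ge1$, as the following squares in $\mathbb C$:
$$K_k=[-4,4]^2,\qquad U_k=(-5,5)^2,\qquad U_k^+=(-6,6)^2 .$$
All these sets contain $0$ and are uniformly bounded. By uniform continuity there is $\kappa\in(0,1/2)$, independent of $c$ and $k$, such that $\mathbb D(y,2\kappa)\subset U_k$ for $y\in K_k$ and $\mathbb D(y,2\kappa)\subset U_k^+$ for $y\in U_k$.

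The construction uses an integer $m$, always assumed sufficiently large. In Sections 3–5, constants $C$ and implied constants are independent of $m$, $k$ and $c$ unless stated otherwise.

## 3. The function

For $k\ge0$ put
$$\ell_k=m\,(k+1)!,\qquad n_k=2^{\ell_k}.$$
By (1), the sequence $\lfloor\psi(l)-l\rfloor$, $l=0,1,2,\dots$, increases by $0$ or $1$ at each step. Let $S$ be the set of $l\ge1$ at which it increases, so that $\#(S\cap[1,l])=\lfloor\psi(l)-l\rfloor$. For $k\ge1$ let
$$E_k=\Big\{\sum_{l\in S,\ l\le\ell_k}\epsilon_l2^{-l}:\ \epsilon_l\in\{0,1\}\Big\}\subset[0,1)\cap n_k^{-1}\mathbb Z .$$
Set $M_k=n_k\,\#E_k$, $d_1=2^m$ and $d_{k+1}=d_k+M_k$. Then
$$n_k\le M_k\le 2^{\psi(\ell_k)}\le n_k^2,\qquad n_{k-1}\le d_k\le2n_{k-1}^2.\tag{2}$$

Define radii by $\log R_1=1.5\,g\,2^m$ and $R_{k+1}=e^{\Delta_k}R_k$, where
$$\Delta_1=(d_1-1)\log R_1,\qquad\Delta_{k+1}=d_k\Delta_k+n_k\sum_{a\in E_k}(\Delta_k-2-a).$$
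The recursion and induction give
$$\Delta_{k+1}\ge d_{k+1}(\Delta_k-3),\qquad\Delta_k\ge10d_k.\tag{3}$$

Our function is
$$f(z)=f_c(z)=p(z)\prod_{k\ge1}q_k(z),\qquad p=P_c^m,\qquad q_k(z)=\prod_{a\in E_k}\Big(1+\Big(\frac z{e^{2+a}R_k}\Big)^{n_k}\Big).$$
Only $p$ depends on $c$.

Put $\mu_k(z)=R_{k+1}(z/R_k)^{d_k}$. Then $\mu_1(z)=z^{d_1}$. Moreover $\mu_{k+1}/\mu_k$ is the leading monomial of $q_k$: the degrees agree, and so do the values at $R_{k+1}$, by the definition of $\Delta_{k+1}$.

**Lemma 3.** *The function $f$ is transcendental entire, and it is jointly holomorphic in $(c,z)$. We have:*

*(a) $f=p\,e^{\eta_0}$ for $|z|\le eR_1$;*

*(b) $f=\mu_k\,e^{\eta_k}$ for $e^4R_{k-1}\le|z|\le eR_k$ if $k\ge2$, and for $e^{-6}R_1\le|z|\le eR_1$ if $k=1$;*

*(c) $f=\mu_kq_k\,e^{\tilde\eta_k}$ for $e^{-6}R_k\le|z|\le e^6R_k$, $k\ge1$.*

*The functions $\eta_k,\tilde\eta_k$ are holomorphic and tend to $0$ as $m\to\infty$, uniformly in $z,k,c$.*

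*Proof.* The numbers $n_ka$, $a\in E_k$, are distinct integers in $[0,n_k)$. Summing geometric series gives
$$q_k=\exp O(e^{-n_k})\ \text{ for }|z|\le eR_k,\qquad q_k=\frac{\mu_{k+1}}{\mu_k}\exp O(e^{-n_k})\ \text{ for }|z|\ge e^4R_k,$$
with holomorphic exponents. So the product converges locally uniformly, and $f$ is a non-zero entire function with infinitely many zeros.

For $|z|\ge e^{-6}R_1$ we have $|P_c^l(z)|\ge|z|$ for all $l$, and hence
$$p(z)=z^{2^m}\prod_{l=0}^{m-1}\big(1+c/P_c^l(z)^2\big)^{2^{m-1-l}}=\mu_1(z)\exp O(2^mR_1^{-2}).$$
Multiplying these estimates proves the lemma. ∎

By (b) and the maximum principle, for $k\ge1$,
$$|f(z)|\le e^{1-4d_k}R_{k+1}<e^{-4}R_{k+1}\qquad\text{if }|z|\le e^{-4}R_k.\tag{4}$$

We use the coordinates $\pi_0(y)=y$ and $\pi_k(y)=R_ke^y$ for $k\ge1$. The sets $\pi_k(U_k)$, $k\ge0$, are pairwise disjoint. For $k\ge1$, the set $\pi_k(K_k)$ is the annulus $e^{-4}R_k\le|z|\le e^4R_k$. Put
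$$X_k=J(f)\cap\pi_k(K_k)\qquad(k\ge0).$$

**Lemma 4.** *We have $J(f)=\bigcup_{k\ge0}X_k$ and $f(X_k)\subset X_0\cup\dots\cup X_{k+1}$.*

*Proof.* The complement of $\bigcup_k\pi_k(K_k)$ is the union of the open sets
$$B_0=\{G_c(z)>1.6g,\ |z|<e^{-4}R_1\},\qquad B_k=\{e^4R_k<|z|<e^{-4}R_{k+1}\}\quad(k\ge1).$$
On $B_0$, Lemma 3(a) and (Q1) give $\log|f|\ge1.6\,g\,2^m-O(1)>\log R_1+4$. On $B_k$ with $k\ge1$, Lemma 3(b) and (3) give
$$|f|\ge R_{k+2}\exp\big(d_{k+1}(4-\Delta_k)-1\big)\ge R_{k+1}e^{d_{k+1}-1}>e^4R_{k+1}.$$
Together with (4), this shows that $f(B_k)\subset B_{k+1}$ for all $k\geq0$. The iterates therefore tend to infinity uniformly on each $B_k$, so $B_k$ lies in the Fatou set. The second assertion follows from (4) and the invariance of $J(f)$. ∎

The zeros of $q_k\circ\pi_k$ are simple and form the $1/n_k$-separated set
$$Z_k^*=\{2+a+(2b+1)\pi i/n_k:\ a\in E_k,\ b\in\mathbb Z\}.$$
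Let $Z_k=\{\omega\in Z_k^*:|\operatorname{Im}\omega|<\pi\}$. It has $M_k$ elements, one in each class modulo $2\pi i$. The discs $\mathbb D_\omega=\mathbb D(\omega,1/(2n_k))$, $\omega\in Z_k^*$, are pairwise disjoint.

**Lemma 5.** *There is an absolute constant $\alpha>0$ such that*
$$|f(\pi_k(\zeta))|\ge L_k:=\alpha\, e^{d_k}R_{k+1}$$
*whenever $k\ge1$, $1\le\operatorname{Re}\zeta\le6$ and $\zeta\notin\bigcup_{\omega\in Z_k^*}\mathbb D_\omega$.*

*Proof.* By Lemma 3(c), it suffices to bound $|q_k(\pi_k(\zeta))|=\prod_a|1+e^{v_a}|$ below by an absolute constant. Here $v_a=n_k(\zeta-2-a)$.

Distinct $v_a$ differ by non-zero integers. Since $|1+e^v|\ge1-e^{-|\operatorname{Re}v|}$, the factors with $|\operatorname{Re}v_a|\ge1/2$ have product at least $\prod_{l\ge0}(1-e^{-l-1/2})^2>0$.

At most one factor remains. For it, $|\operatorname{Re}v_a|<1/2$ and $\operatorname{dist}(v_a,\pi i+2\pi i\mathbb Z)\ge1/2$. It is bounded below by periodicity and compactness. ∎

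## 4. The inverse branches

We define a directed graph with vertices $0,1,2,\dots$. An edge $\gamma$ from $k$ to $j$ will carry a holomorphic map
$$\varphi_\gamma:U_j\to K_k\qquad\text{with}\qquad f\circ\pi_k\circ\varphi_\gamma=\pi_j.\tag{5}$$

**Lemma 6.** *Let $T:U_j^+\to\mathbb C$ be holomorphic with $|T(y)-y|\le\kappa/2$. For $y\in U_j$, the equation $T(y')=y$ has exactly one solution $y'=H(y)$, and it is simple. The map $H$ is holomorphic, with $|H(y)-y|\le\kappa/2$ and $1/2\le|H'|\le2$. If $j\ge1$, then $|H(y_1)-H(y_2)|\ge|y_1-y_2|/2$.*

*Proof.* Any solution lies within $\kappa/2$ of $y$, and Rouché's theorem on $\mathbb D(y,\kappa)$ gives exactly one. Cauchy's estimate gives $|T'-1|\le1/2$ on the $\kappa$-neighbourhood of $U_j$. For $j\ge1$ this neighbourhood is convex, so $T$ is $2$-Lipschitz on it. ∎

There are three kinds of edges.

**Inner edges, from $0$ to $j\in\{0,1\}$.** The critical values of $p$ are $P_c^l(0)$ for $1\le l\le m$. At these points $1.98g\le G_c\le1.01\,g\,2^m$. On $U_0^+$ we have $G_c<1.8g$, and on $\pi_1(U_1^+)$ we have $G_c=1.5\,g\,2^m+O(1)$. So $\pi_j(U_j^+)$ contains no critical value of $p$.

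As $U_j^+$ is simply connected, there are exactly $2^m$ holomorphic maps $\theta$ on $U_j^+$ with $p\circ\theta=\pi_j$. They take values in $K_0$, because $G_c\circ\theta=2^{-m}G_c\circ\pi_j$. By Lemma 3(a), $f\circ\theta=\pi_j\circ T_\theta$, where
$$T_\theta(y)=y\,e^{\eta_0(\theta(y))}\quad(j=0),\qquad T_\theta(y)=y+\eta_0(\theta(y))\quad(j=1).$$
Let $H_\theta$ be given by Lemma 6. Each $\theta$ defines an edge, with map $\theta\circ H_\theta$.

**Ring edges, from $k\ge1$ to $k+1$.** For each integer $b\in(-d_k/2,d_k/2]$, let $\theta(y)=(y+2\pi ib)/d_k$. This maps $U_{k+1}^+$ into $K_k\cap\{|\operatorname{Re}\zeta|<1\}$. By Lemma 3(b), $f\circ\pi_k\circ\theta=\pi_{k+1}\circ T_\theta$, where
$$T_\theta(y)=y+\eta_k(\pi_k(\theta(y))).$$
We obtain $d_k$ edges, with maps $\varphi_\gamma=\theta\circ H_\theta$. They satisfy
$$|\varphi_\gamma'|\le\frac2{d_k},\qquad|\varphi_\gamma(y_1)-\varphi_\gamma(y_2)|\ge\frac{|y_1-y_2|}{2d_k}.\tag{6}$$

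**Petal edges, from $k\ge1$ to $j\in\{0,\dots,k+1\}$.** Let $\omega\in Z_k$, so that $\mathbb D_\omega\subset K_k$. The function $f\circ\pi_k$ has exactly one zero in $\mathbb D_\omega$, and by Lemma 5 it has modulus at least $L_k$ on the boundary. By Rouché's theorem, each $u\in\mathbb D(0,L_k)$ has exactly one preimage $\chi_\omega(u)$ in $\mathbb D_\omega$, and $\chi_\omega$ is holomorphic.

Cauchy's estimate gives $|\chi_\omega'|\le1/L_k$ on $\mathbb D(0,L_k/2)$. For $j\le k+1$, both $|\pi_j|$ and $|\pi_j'|$ are at most $e^5R_{k+1}<L_k/2$ on $U_j$. So each pair $(\omega,j)$ defines an edge, with map $\varphi_\gamma=\chi_\omega\circ\pi_j$. There are $(k+2)M_k$ petal edges from $k$, and they satisfy
$$|\varphi_\gamma'|\le Ce^{-d_k}.\tag{7}$$

**Lemma 7.** *(i) If $\gamma\ne\gamma'$ are edges from $k$ to $j$ and $y\in U_j$, then $\pi_k(\varphi_\gamma(y))\ne\pi_k(\varphi_{\gamma'}(y))$.*

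*(ii) If $z\in X_k$, $y\in K_j$ and $f(z)=\pi_j(y)$, then $z=\pi_k(\varphi_\gamma(y))$ for some edge $\gamma$ from $k$ to $j$.*

*Proof.* First consider a pair $(k,j)$ joined by inner or ring edges. Put $F=p$ if $k=0$, and $F=\mu_k$ otherwise. For each $y'\in U_j^+$, the points $\pi_k(\theta(y'))$ list the solutions of $F(z)=\pi_j(y')$ without repetition.

Suppose that $z$ lies in the domain of $\eta_k$, that $y\in U_j$, and that $f(z)=\pi_j(y)$. Put $y'=ye^{-\eta_k(z)}$ if $j=0$, and $y'=y-\eta_k(z)$ otherwise. Then $y'\in U_j^+$ and $F(z)=\pi_j(y')$. By the definition of $T_\theta$,
$$z=\pi_k(\theta(H_\theta(y)))\iff z=\pi_k(\theta(y')),$$
since either equality forces $H_\theta(y)=y'$. So exactly one $\theta$ has this property.

This proves (i) when neither edge is a petal edge. The remaining cases of (i) hold because the sets $\pi_k(\mathbb D_\omega)$, $\omega\in Z_k$, are disjoint and lie in $\{|z|>eR_k\}$, whereas ring edges give points with $|z|<eR_k$.

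For (ii), Lemma 4 gives $j\le k+1$. The argument above settles the case $k=0$. It also settles the case $k\ge1$, $|z|\le eR_k$: here $|f(z)|\ge e^{-4d_k-1}R_{k+1}>e^4R_k$ by (3), so $j=k+1$.

Otherwise $z=\pi_k(\zeta)$ with $1<\operatorname{Re}\zeta\le4$. Since $|f(z)|<L_k$, Lemma 5 shows that $\zeta$ lies in some $\mathbb D_\omega$. After translating by a multiple of $2\pi i$, we may assume $\omega\in Z_k$. Then $\zeta=\chi_\omega(\pi_j(y))$. ∎

### Paths

For a path $w=\gamma_1\cdots\gamma_n$ of length $|w|=n$ and terminal vertex $\tau(w)$, put
$$\varphi_w=\varphi_{\gamma_1}\circ\dots\circ\varphi_{\gamma_n},\qquad\rho_w=\max_{K_{\tau(w)}}|\varphi_w'|.$$
Then $\rho_{vw}\le\rho_v\rho_w$. Let $\mathcal W$ be the set of paths starting at $0$. It includes the empty path, whose map is the identity on $U_0$. For $w\in\mathcal W$, (5) gives
$$f^{|w|}\circ\varphi_w=\pi_{\tau(w)},\tag{8}$$
and Cauchy's estimate gives $\rho_w\le C$.

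By (8), $\varphi_w$ is univalent on $U_0$ if $\tau(w)=0$. Otherwise it is univalent on every disc of radius $1$ in $U_{\tau(w)}$. Koebe's distortion theorem therefore gives a constant $D=D(c)\ge1$, independent of $m$ and $w$, such that for $w\in\mathcal W$ and $y,y'\in K_{\tau(w)}$,
$$\begin{gathered}\rho_w\le D|\varphi_w'(y)|,\qquad|\varphi_w(y)-\varphi_w(y')|\le D\rho_w|y-y'|,\\ |\varphi_w(y)-\varphi_w(y')|\ge D^{-1}\rho_w|y-y'|\quad\text{if }\tau(w)=0.\end{gathered}\tag{9}$$
In particular,
$$\rho_{vw}\ge D^{-1}\rho_v\rho_w\qquad(v\in\mathcal W).\tag{10}$$

## 5. Choosing the parameter

A *loop* is a non-empty path from $0$ to $0$. Let $I$ be the set of loops that visit $0$ only at their ends. Each loop is uniquely a concatenation of elements of $I$. Define
$$h(c)=\inf\Big\{\sigma>0:\ \sum_{w\text{ a loop}}\rho_w^\sigma<\infty\Big\}.$$
Since $\rho_w$ is bounded, the series converges for every $\sigma>h(c)$.

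**Lemma 8.** *(a) We have $\sum_{w\in I,\,|w|>1}\rho_w=O(2^{-m})$.*

*(b) If $\sigma>\max\{1,h(c)\}$, then $\sum_{w\in\mathcal W}\rho_w^\sigma<\infty$.*

*Proof.* Call a path a *block* if it consists of zero or more ring edges followed by one petal edge. By (6), the sum of $\rho_\gamma$ over the ring edges from a given vertex is at most $2$. By (7), the sum of $\rho_w$ over the blocks from a given vertex is therefore at most
$$\beta:=C\sum_{l\ge1}2^l(l+2)M_l\,e^{-d_l}.$$
Write $\nu=n_{l-1}=2^{m\,l!}$. Each of $2^m$, $2^l$ and $l+2$ is at most $\nu$. By (2), $M_l\le\nu^{2l+2}$ and $d_l\ge\nu$. Hence
$$2^m\,2^l(l+2)M_l\,e^{-d_l}\le\nu^{2\log_2\nu+5}e^{-\nu}\le C/\nu.$$
Summing over $l$ gives $2^m\beta=O(2^{-m})$. In particular, $\beta\le1/2$.

An element of $I$ of length greater than $1$ is an inner edge from $0$ to $1$ followed by one or more blocks. So the sum in (a) is at most $C2^m\sum_{n\ge1}\beta^n=O(2^{-m})$.

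For (b), split each path at its last visit to $0$. As $\sigma>h(c)$, it suffices to sum over the non-empty paths that never return to $0$. Such a path consists of an inner edge from $0$ to $1$, then zero or more blocks, then zero or more ring edges.

Each block has $\rho_w\le1$, so the sum of $\rho_w^\sigma$ over the blocks from a given vertex is at most $1/2$. The corresponding sum over strings of $n$ ring edges from a given vertex is at most
$$\prod_{l=1}^n2^\sigma d_l^{1-\sigma},$$
by (6) and because $d_l$ increases. These products are summable in $n$, since $\sigma>1$ and $d_l\to\infty$. ∎

**Lemma 9.** *We have $\dim_HX_0\ge h(c)$. In particular, $h(c)\le2$.*

*Proof.* First we show that the sets $\varphi_w(U_0)$, $w\in I$, are disjoint. Suppose $z=\varphi_w(y)=\varphi_{w'}(y')$. The sets $\pi_k(U_k)$ are disjoint, so the orbit of $z$ determines the vertices along both paths. Hence $w$ and $w'$ have the same length $n$ and the same vertices, and $y=y'=f^n(z)$. Applying Lemma 7(i) from the last edge backwards gives $w=w'$. By univalence, the sets $\varphi_w(U_0)$, $w\in I^n$, are also disjoint for each $n$.

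The maps $\varphi_w$, $w\in I$, send $U_0$ into its compact subset $K_0$. They therefore contract its hyperbolic metric uniformly. So $\rho_w\le C'\lambda^n$ for $w\in I^n$, with $C'$ and $\lambda<1$ depending on $c$.

Let $0<\sigma<\sigma'<h(c)$, and put $\Sigma_n=\sum_{w\in I^n}\rho_w^{\sigma'}$. Then $\sum_n\Sigma_n=\infty$. If one $\Sigma_n$ is infinite, so are all later ones, by (10). In any case $\Sigma_n\ge n^{-2}$ for infinitely many $n$. Along those $n$,
$$\sum_{w\in I^n}\rho_w^\sigma\ge(C'\lambda^n)^{\sigma-\sigma'}n^{-2}\to\infty .$$
We can thus choose $n$ and a finite set $I'\subset I^n$ such that $D\rho_w<1$ on $I'$ and $\sum_{w\in I'}(\rho_w/D)^\sigma\ge1$.

By (9), the maps $\varphi_w$, $w\in I'$, are contractions of $K_0$ with lower Lipschitz bounds $\rho_w/D$. Their images are disjoint. By the standard lower bound for such systems [10, Proposition 9.7], their attractor has Hausdorff dimension at least $\sigma$.

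The fixed points of compositions of these maps are dense in the attractor. By (8), they are repelling periodic points of $f$. So the attractor lies in $X_0$. ∎

**Proposition 10.** *If $m$ is large enough, then $h(c)=s$ for some $c\in\Gamma$.*

*Proof.* We first show that $h$ is continuous, using Harnack's inequality as in Ransford [13].

Let $\Lambda'\subset\Lambda$ be a disc. For $j\in\{0,1\}$, the $2^m$ simple roots of $P_c^m(z)=\pi_j(0)$ are holomorphic functions of $c\in\Lambda'$. They label the maps $\theta$, and hence the inner edges, consistently over $\Lambda'$. The labels of the other edges do not depend on $c$.

By path lifting and the implicit function theorem, each edge map is jointly holomorphic in $(c,y)$. For a loop $w$, the function $c\mapsto\varphi_w'(0)$ is therefore holomorphic. It has no zeros, by (8), and its modulus is less than a constant $C_0$ independent of $w$ and $c$. Thus
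$$u_w(c)=\log\big(C_0/|\varphi_w'(0)|\big)$$
is positive and harmonic on $\Lambda'$. By (9), $h(c)$ is the critical exponent of $\sum_we^{-\sigma u_w(c)}$.

Fix $c_*\in\Lambda'$ and $A>1$. By Harnack's inequality, for $c$ close to $c_*$ we have $A^{-1}u_w(c_*)\le u_w(c)\le Au_w(c_*)$ for all $w$. Hence $A^{-1}h(c_*)\le h(c)\le Ah(c_*)$, which proves continuity.

Next let $c\in\{c_0,c_1\}$. For an inner edge $\gamma$ from $0$ to $0$, Lemma 6 and Koebe's theorem show that $\rho_\gamma$ is comparable to $|\theta'(0)|=|p'(\theta(0))|^{-1}$, with constants independent of $m$. So the sum of $\rho_\gamma^\sigma$ over these edges is comparable to the sum in (Q3).

At $c_0$, (Q3) and Lemma 8(a) give $\sum_{w\in I}\rho_w<1$ for large $m$. By submultiplicativity, $h(c_0)\le1\le s$.

At $c_1$, fix $\sigma\in(s,\dim_HJ(P_{c_1}))$. For large $m$, (Q3) gives $\sum_\gamma(\rho_\gamma/D)^\sigma\ge1$. By (10), $\sum_{w\in I^n}\rho_w^\sigma\ge1$ for every $n$. Hence $h(c_1)\ge\sigma>s$.

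Since $\Gamma$ is connected, the intermediate value theorem completes the proof. ∎

## 6. Proof of Theorem 2

Fix $m$ and $c$ as in Proposition 10. Constants may now depend on both. By Lemma 8(b),
$$\sum_{w\in\mathcal W}\rho_w^{s+\varepsilon}<\infty\qquad\text{for every }\varepsilon>0.\tag{11}$$

### 6.1. Hausdorff dimension

Let $z\in X_0$ and $n\ge0$. By Lemma 4, $f^n(z)=\pi_j(y)$ for some $j$ and some $y\in K_j$. Applying Lemma 7(ii) $n$ times gives a representation
$$z=\varphi_w(y),\qquad w\in\mathcal W,\quad|w|=n,\quad y\in K_{\tau(w)}.\tag{12}$$
So $X_0$ is covered by the sets $\varphi_w(K_{\tau(w)})$ with $|w|=n$, which have diameter at most $C\rho_w$. By (11), $\sum_{|w|=n}\rho_w^{s+\varepsilon}\to0$. Hence $\dim_HX_0\le s$, and Lemma 9 gives equality.

Every point of $X_{k+1}$ has a preimage in $X_k$, given by an inner or ring edge. Thus
$$X_k\subset f^k(X_0)\qquad(k\ge0).\tag{13}$$
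Each $f^k$ is Lipschitz on bounded sets, so $\dim_HJ(f)=s$.

### 6.2. The positions of the pieces

With absolute constants,
$$N(Z_k,2^{-x})\asymp2^{\psi(x)}\qquad(0\le x\le\ell_k).\tag{14}$$
It suffices to check this for integers $x$. The set $Z_k$ is the product of $2+E_k$ and an arithmetic progression with $n_k$ terms and step $2\pi/n_k$. The first factor meets exactly $2^{\lfloor\psi(x)-x\rfloor}$ half-open dyadic intervals of length $2^{-x}$. The second meets $\asymp2^x$ of them. This proves (14).

The role of the fixed point set in [3] is played by
$$A_k=\{\varphi_\gamma(0):\gamma\text{ is an edge starting at }k\}\subset K_k.$$
We claim that
$$N(A_k,2^{-x})\le C(1+x)2^{\psi(x)}\qquad(k\ge0,\ x\ge0).\tag{15}$$
The set $A_0$ is finite, so let $k\ge1$.

The ring edges contribute $d_k$ points, all within $1/d_k$ of the segment $[-\pi i,\pi i]$. These can be covered by $C2^x\le C2^{\psi(x)}$ sets of diameter $2^{-x}$.

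The petal edges contribute at most $(k+2)M_k$ points, all within $2^{-\ell_k}$ of $Z_k$. If $x\le\ell_k$, we apply (14). If $x>\ell_k$, then $(k+2)M_k\le(1+x)2^{\psi(x)}$ by (2). This proves (15).

### 6.3. The upper bound for covering numbers

Let $r=2^{-x}<1$. We show that
$$N(X_0,r)\le C\sum_{w\in\mathcal W,\ \rho_w>r}N\big(A_{\tau(w)},\,r/\rho_w\big).\tag{16}$$
In words, pieces smaller than $r$ are replaced by their positions, and larger pieces are rescaled.

Fix $z\in X_0$. In any representation (12), equation (8) gives
$$|\varphi_w'(y)|=\frac{|\pi_{\tau(w)}'(y)|}{|(f^n)'(z)|}.$$
The numerator equals $1$ if $f^n(z)\in X_0$, and $|f^n(z)|$ otherwise. So $\lambda_n:=|\varphi_w'(y)|$ depends only on $z$ and $n$. We have $\lambda_0=1$, and $\lambda_n\to0$ by (11). Choose $n$ with $\lambda_n>r\ge\lambda_{n+1}$.

Write $z=\varphi_w(\varphi_\gamma(y))$ with $|w|=n$ and $y\in K_{\tau(\gamma)}$. Then $\rho_w\ge\lambda_n>r$, while $\rho_{w\gamma}\le D\lambda_{n+1}\le Dr$. By (9), $z$ lies within $Cr$ of $\varphi_w(\varphi_\gamma(0))$.

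So $X_0$ lies in the $Cr$-neighbourhood of $\bigcup_{\rho_w>r}\varphi_w(A_{\tau(w)})$. Since $\varphi_w$ is $D\rho_w$-Lipschitz on $K_{\tau(w)}$, this proves (16).

For a term of (16), write $\min\{\rho_w,1\}=2^{-u}$, where $0\le u<x$. Recall that $\rho_w\le C$. By (15) and then (1), the term is at most
$$C(1+x)2^{\psi(x-u)}\le C(1+x)2^{\psi(x)}\rho_w^s\le C(1+x)2^{\psi(x)+\varepsilon x}\rho_w^{s+\varepsilon}.$$
We sum using (11). As $\varepsilon>0$ is arbitrary,
$$\log_2N(X_0,2^{-x})\le\psi(x)+o(x).\tag{17}$$

### 6.4. The lower bound for covering numbers

Given large $x$, choose $k\ge2$ with $\ell_{k-1}\le x\le\ell_k$. Fix $z_0\in X_0$ and put
$$Y_k=\{\chi_\omega(z_0):\omega\in Z_k\}\subset K_k.$$
Then $\pi_k(Y_k)\subset J(f)$. Each point of $Z_k$ is within $2^{-\ell_k}$ of $Y_k$, so (14) gives $N(Y_k,2^{-x})\ge C^{-1}2^{\psi(x)}$.

Let $w$ be any path of ring edges from $1$ to $k$. Then $\pi_1(\varphi_w(Y_k))\subset X_1$. The set $\varphi_w(K_k)$ has diameter less than $1$, and $R_1$ is large, so $\pi_1$ does not decrease distances on it. By (6), $\pi_1\circ\varphi_w$ shrinks distances by a factor of at most
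$$\Theta_k=\prod_{l=1}^{k-1}2d_l.$$
Therefore
$$N(X_1,2^{-x})\ge C^{-1}\Theta_k^{-2}\,N(X_1,2^{-x}/\Theta_k)\ge C^{-1}\Theta_k^{-2}\,2^{\psi(x)}.$$
By (2),
$$\log_2\Theta_k\le\sum_{l=1}^{k-1}(2+2\ell_{l-1})=O(\ell_{k-2})=O(\ell_{k-1}/k)=o(x).$$
This is the delay mentioned in the introduction: $\Theta_k$ involves only the zeros of generations up to $k-2$. We conclude that
$$\log_2N(X_1,2^{-x})\ge\psi(x)-o(x).\tag{18}$$

### 6.5. Arbitrary open sets

Let $V$ be a bounded open set meeting $J(f)$. By (13), $J(f)\cap V$ lies in finitely many Lipschitz images of $X_0$. So the upper bound (17) holds for $J(f)\cap V$.

By Montel's theorem, $\bigcup_nf^n(V)$ omits at most one point of $\mathbb C$. Any preimage of an omitted point is also omitted. But every $u\in\mathbb C$ has infinitely many preimages, namely the points $\pi_k(\chi_\omega(u))$ for large $k$. Hence $\bigcup_nf^n(V)=\mathbb C$.

By compactness and the complete invariance of $J(f)$, finitely many of the sets $f^n(J(f)\cap V)$ cover $X_1$. These are Lipschitz images of $J(f)\cap V$. So the lower bound (18) also holds for $J(f)\cap V$.

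### 6.6. Order of growth

The coefficient of the monomial $\mu_k$ is at most $1$, so $R_{k+1}=\mu_k(R_k)\le R_k^{d_k}$. If $k\ge2$ and $e^{-4}R_k\le R\le e^{-4}R_{k+1}$, then (4) and (2) give
$$\log\log\max_{|z|=R}|f(z)|\le\log\log R_{k+2}\le O(\ell_k)+\log\log R_k.$$
Now $\log R_k\ge\Delta_{k-1}\ge2^{\ell_{k-2}}$, whereas $\ell_k=k(k+1)\ell_{k-2}$. So the right-hand side is $o(\log R)$, and $f$ has order zero. This completes the proof of Theorem 2. ∎
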